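\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[subsection]{Question}
\newtheorem{hypothesis}[subsection]{Hypothesis}
\newtheorem{example}[subsection]{Example}
\newtheorem{notation}[subsection]{Notation}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
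\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sF}{\mathsf F}
\newcommand{\bL}{\bar\Lambda}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Slopes of eigenvarieties near the boundary of weight space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime. We determine the limiting distribution of the $U_p$-slopes of automorphic forms of fixed weight and tame level, as the conductor of the nebentypus at $p$ tends to infinity. We treat definite unitary groups of every rank and definite quaternion algebras, over totally real fields in which $p$ may decompose arbitrarily. The limit is a box spline attached to the positive roots. The error term saves a power of the conductor, and the same law holds for each residual eigensystem. This gives the leading term of the spectral halo in higher rank, at classical weights. The corresponding lower bound for the Newton polygon is proved for every reductive group that is compact at infinity and quasi-split at $p$.
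\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$, and let $v$ be the valuation on $\overline\QQ_p$ with $v(p)=1$. The \emph{slopes} of an operator are the valuations of its eigenvalues. Following Coleman--Mazur \cite{CM} and Buzzard--Kilford \cite{BK}, Wan, Xiao and Zhang \cite{WXZ} conjectured that the $U_p$-slopes of modular forms with nebentypus of conductor $p^m$ are $p^{-m}$ times the terms of a fixed finite union of arithmetic progressions. For a definite quaternion algebra over $\QQ$ and $m\geq4$, they located every slope within an interval of length one. Liu, Wan and Xiao \cite{LWX} then established the progressions for large $m$. In particular, the slopes in weight two become uniformly distributed in $[0,1]$.

\begin{question}\label{Q}
For a group of higher rank, how are the $U_p$-slopes distributed as the conductor at $p$ tends to infinity?
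\end{question}

The question already arises for Hilbert modular forms at an inert prime. This paper answers it for Hilbert modular forms and for definite unitary groups.

\subsection{The geometry of the eigenvariety}
Characters of large conductor lie near the boundary of weight space. There the eigencurve breaks into pieces on which the slope is proportional to the valuation of the weight parameter. This \emph{spectral halo} has been applied to the parity of Selmer ranks \cite{JN} and to symmetric power functoriality \cite{NT}.

The arguments of \cite{WXZ,LWX} compare a lower bound for the Newton polygon with the determinant of $U_p$ on classical forms. The two agree because the classical forms have the smallest slopes. With more than one positive root, non-classical slopes are interspersed with classical ones, and this comparison is lost; see the discussion in \cite{Ye}. Question~\ref{Q} asks what replaces the halo to leading order.

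\subsection{Main results}
Let $G$ be a connected reductive group over $\QQ$, not a torus, with $G(\RR)$ compact. Suppose that $G_{\QQ_p}$ has a Borel subgroup $B=TN$. Let $\Phi^+$ be the set of positive roots over $\overline\QQ_p$, and put $d=\#\Phi^+$. We fix a neat tame level, an irreducible algebraic representation $V$ of $G$ (the weight), and a compact open subgroup $T_0\subset T(\QQ_p)$.

For a finite order character $\psi$ of $T_0$, let $S(\psi)$ be the space of classical finite slope forms of weight $V$ and nebentypus $\psi$. Let $p^m$ be the conductor of $\psi$, let $p^{m_\alpha}$ be its conductor along the coroot $\alpha^\vee$, and put $m_-=\min_\alpha m_\alpha$. Precise definitions are in Section~\ref{S:forms}. We always assume that $m_-$ is sufficiently large. Then
\[
R:=\dim S(\psi)=c_0\dim V\prod_{\alpha\in\Phi^+}p^{m_\alpha}
\]
for a constant $c_0>0$ (Corollary~\ref{C:jacquet}).

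Fix a cocharacter $\omega$ of the maximal split subtorus $A\subset T$ such that $a_\alpha:=\langle\alpha,\omega\rangle>0$ for all $\alpha\in\Phi^+$. Let $U_p$ be the Hecke operator attached to $t=\omega(p)$, and let $s_1\leq\dots\leq s_R$ be its slopes on $S(\psi)$.

Our model for the slopes is the random vector
\begin{equation}\label{E:model}
\Xi=\nu+\sum_{\alpha\in\Phi^+}x_\alpha\,\alpha\ \in X^*(A)\otimes\RR .
\end{equation}
Here $\nu$ is uniformly distributed among the weights of $V$, counted with multiplicity, each $x_\alpha$ is uniform on $[0,1]$, and all are independent. The law of $\sum x_\alpha\alpha$ is the \emph{box spline} of the positive roots. Put $\sF(\tau)=\mathrm{Prob}(\langle\Xi,\omega\rangle\leq\tau)$, and let $\sF^{-1}$ be the quantile function.

\begin{thm}\label{T:A}
For $1\leq n\leq R$ we have
\[
s_1+\dots+s_n\ \geq\ R\int_0^{n/R}\sF^{-1}(y)\,dy-O\big(np^{-m_-/3}\big).
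\]
For $n=R$, equality holds up to the error term.
\end{thm}

This is proved in Section~\ref{S:Up}. Our main theorem says that the bound is asymptotically attained everywhere. It concerns the following groups, where $F$ is a totally real field in which \emph{$p$ may decompose in any way}.
\begin{itemize}
\item[(Q)] $G=\Res_{F/\QQ}(D^\times/F^\times)$, for a totally definite quaternion algebra $D$ over $F$ that is split above $p$.
\item[(U)] $G=\Res_{F/\QQ}\mathrm U$, for a totally definite unitary group $\mathrm U$ of any rank attached to a CM extension $E/F$. We make the customary assumptions: $E/F$ is unramified at finite places and split above $p$, the group $\mathrm U$ is quasi-split at finite places, and the level is hyperspecial at inert places.
\end{itemize}

\begin{thm}\label{T:B}
Let $G$ be of type \textup{(Q)} or \textup{(U)}, and put $\eta=m^{1/3}p^{-m_-/9}$. Then, uniformly in $\tau\in\RR$,
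\[
\frac1R\,\#\{n: s_n\leq\tau\}=\sF(\tau)+O(\eta).
\]
\end{thm}

This is proved in Section~\ref{S:upper}, for every $G$ satisfying Hypothesis~\ref{H:hecke}. There is no condition on $p$ or on the residual representations. The conductors $m_\alpha$ may be very unequal, since $m_-\geq 4\log_pm$ is enough to make $\eta\to0$. Varying $\omega$ shows that the full Newton points equidistribute for the law of $\Xi$ (Corollary~\ref{C:vector}).

At the bottom of the spectrum we obtain the analogue of the factor $p^{-m}$ in \cite{WXZ}, with an exact constant.

\begin{thm}\label{T:C}
Let $G$ be as in Theorem~\ref{T:B}. There is a constant $c>0$ such that, if $n\leq cR$ and $n/(\eta R)\to\infty$, then
\[
s_n-\min_\nu\langle\nu,\omega\rangle\ \sim\ \Big(\frac{d!\,n}{c_0}\prod_{\alpha\in\Phi^+}\frac{a_\alpha}{p^{m_\alpha}}\Big)^{1/d}.
\]
\end{thm}

These slopes are non-critical. By the classicality theorem \cite{Loe}, the same formula therefore gives the $n$th slope of the overconvergent forms of this weight.

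Finally, the law does not depend on the residual eigensystem.

\begin{thm}\label{T:D}
Let $G$ be as in Theorem~\ref{T:B}, and let $T_0$ be a pro-$p$ group. For each system $\bar\theta$ of tame Hecke eigenvalues in $\overline{\mathbb F}_p$ there is a number $\delta(\bar\theta)\geq0$, independent of $\psi$, such that the number of slopes $\leq\tau$ on $S(\psi)_{\bar\theta}$ is $R\big(\delta(\bar\theta)\sF(\tau)+O(\eta)\big)$.
\end{thm}

This is proved in Section~\ref{S:residual}.

The proof of Theorem~\ref{T:B} has a local part and a global part.

(1) At a suitable intermediate level, $G(\QQ_p)$ acts through a finite Heisenberg group, and a form $f$ becomes a collection of functions on roots of unity. Newton interpolation then defines a family of valuations $\varphi_f(u)$, concave in a real parameter $u$, such that
\[
\varphi_{U_pf}(u)=\varphi_f(u+1)+O(p^{-m_-/3})
\]
for $u$ in a fixed interval. This gives Theorem~\ref{T:A}. By concavity, it also controls $U_p^k$ for $k$ up to a power of the conductor.

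(2) To pass from such powers to eigenvalues, the eigenforms must be close to orthogonal for the $p$-adic norm. Rankin--Selberg theory shows that Hecke operators of polynomial height separate them linearly. The product formula then shows that congruences cost only $O(m)$ digits per form, on average. This is negligible compared with the available $k$.

These results are asymptotic and concern classical weights. We do not prove that the eigenvariety decomposes near the boundary, and Theorem~\ref{T:C} does not reach the first $O(\eta R)$ slopes.

\subsection{Relation with other works}
The halo theorem of \cite{LWX} was extended to all elliptic modular forms by Diao and Yao \cite{DY}. For Hilbert modular forms with $p$ totally split, see Johansson--Newton \cite{JN} and Ren--Zhao \cite{RZ}. Exact slope formulas for very generic, locally reducible residual representations are proved in \cite{LTXZ}. All of these concern $\GL_2(\QQ_p)$. At inert primes, Birkbeck \cite{B1,B2} obtained numerical conjectures, and a theorem for $\QQ(\sqrt5)$, $p=2$ and a fixed conductor.

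The closest work is that of Ye \cite{Ye}, for definite unitary groups over $\QQ$. She bounds the Newton polygon from both sides by multiples of $x^{1+1/d}$, with constants that do not match. Her lower bound involves the largest conductor, and her upper bound a geometric mean of the conductors. The geometric mean is what appears in Theorem~\ref{T:C}.

Several of our tools come from elsewhere. The subgroups in Section~\ref{S:Up} are variants of the principal series types of Roche \cite{Ro}, which Ye also uses. The use of $q$-analogues at roots of unity to study $p$-adic norms on Heisenberg representations is due to Ophir and de Shalit \cite{OdS,Op}. Reducing a transfer operator to a Heisenberg model with weighted norms is analogous to the method of Faure and Tsujii \cite{FT}. Separating eigenforms by Rankin--Selberg theory follows Duke--Kowalski \cite{DK} and Brumley \cite{Br}. Bounding congruences by an archimedean estimate for a determinant goes back at least to Murty \cite{Mu}.

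\subsection{Structure of the paper}
Section~\ref{S:forms} defines the spaces of forms. Section~\ref{S:roots} contains three elementary lemmas, which are used in Section~\ref{S:Up} to estimate $U_p$. Section~\ref{S:examples} gives examples. Theorems~\ref{T:B} and~\ref{T:C} are proved in Section~\ref{S:upper}, and Theorem~\ref{T:D} in Section~\ref{S:residual}.

\subsection*{Conventions}
We fix an isomorphism $\overline\QQ_p\cong\CC$. The letter $C$ and the implied constants may depend on $p$, $G$, $V$, $T_0$, $\omega$ and the tame level, but never on $\psi$. The value of $C$ may change from line to line. A basis $(f_j)$ is \emph{orthogonal} for a valuation $w$ on a vector space if $w(\sum c_jf_j)=\min_j(v(c_j)+w(f_j))$. Tensor products of orthogonal bases are orthogonal for the tensor product valuation.

\section{Automorphic forms for a definite reductive group}\label{S:forms}

\subsection{Setup}
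Let $K^p\subset G(\Af^p)$ be the tame level, a product of local compact open subgroups, and put $\cX=G(\QQ)\backslash G(\Af)/K^p$. Since $K^p$ is neat, every compact subgroup of $G(\QQ_p)$ acts freely on $\cX$. Let $G(\QQ_p)$ act on functions $f:\cX\to V$ by
\[
(gf)(x)=g\cdot f(xg),
\]
and let $\cA$ be the space of smooth vectors. It is an admissible representation.

We define $S(\psi)$ to be the subspace of the unnormalized Jacquet module $\cA_N$ on which $T_0$ acts by $\psi$. On it we put $U_p=p^{\sum a_\alpha}\,t$. This agrees with the usual double coset operator; see Corollary~\ref{C:jacquet}.

\subsection{Conductors}
Write $\fg=\bar\fn\oplus\ft\oplus\fn$ for the Lie algebra of $G(\QQ_p)$. Each Galois orbit $o$ of roots gives a $T$-stable $\QQ_p$-subspace $\fg_o$. Fix a $T_0$-stable lattice $L_o\subset\fg_o$. Fix also a lattice $\ft_0\subset\ft$, so small that $\exp$ embeds it in $T_0$ and $[\ft_0,L_o]\subset L_o$ for all $o$.

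Let $\Psi$ be a character of $\QQ_p$ with kernel $\ZZ_p$. Choose a linear form $\xi$ on $\ft$ such that
\[
\psi(\exp H)=\Psi(\xi(H))\qquad(H\in\ft_0),
\]
and extend it by zero on $\bar\fn\oplus\fn$. With $H_\alpha=d\alpha^\vee(1)\in\ft\otimes\overline\QQ_p$, put
\[
m_\alpha=-v(\xi(H_\alpha)).
\]
When $m_\alpha$ is large, it does not depend on the choice of $\xi$. Both $m_\alpha$ and $a_\alpha$ are constant on Galois orbits, and we also write $m_o$, $a_o$. Let $m$ be the least positive integer such that $\psi$ is trivial on $\exp(p^m\ft_0)$. Then $m_\alpha\leq m+C$.

For example, take $\GL_n(F_v)$ and $\psi=(\psi_1,\dots,\psi_n)$. Up to a bounded error, the $m_\alpha$ are the conductor exponents of the $\psi_i/\psi_j$, divided by the ramification index of $F_v$.

\subsection{Hecke actions}
Fix an embedding $G\subset\GL_r$ and a number field $k_0$ over which $V$ is defined. Choose a finite set of primes $\Sigma\ni p$ such that $G$ extends to a reductive subgroup of $\GL_r$ away from $\Sigma$, the representation $V$ extends likewise, and $K_\ell=G(\ZZ_\ell)$ for $\ell\notin\Sigma$.

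Let $\cH$ be the commutative ring spanned by the double coset operators $T_g$ with $g\in G(\Af^\Sigma)$. Define the \emph{height}
\[
\|g\|=\prod_\ell\max_{i,j}\big(|g_{ij}|_\ell,\,|(g^{-1})_{ij}|_\ell\big).
\]
It is a positive integer prime to $p$. It is submultiplicative and constant on double cosets.

\begin{lemma}\label{L:algebraic}
Let $J\subset G(\QQ_p)$ be a compact open subgroup, and let $\psi_J$ be a finite order character of $J$. Then $\cH$ acts semisimply on $\cA^{J,\psi_J}$. The eigensystems $\theta$, with their multiplicities, are permuted by $\mathrm{Gal}(\overline\QQ/k_0(\psi_J))$. There is an integer $C$ such that $\|g\|^C\theta(T_g)$ is an algebraic integer whose conjugates all have absolute value at most $\|g\|^{2C}$.
\end{lemma}

\begin{proof}
Put $\phi(x)=x_pf(x)$. This identifies $\cA^{J,\psi_J}$ with the space of functions $\phi:G(\Af)/K^p\to V$ such that $\phi(\gamma xj)=\psi_J(j)\gamma\phi(x)$ for $\gamma\in G(\QQ)$ and $j\in J$. This space is defined over $k_0(\psi_J)$, and so are the operators $T_g\phi(x)=\sum_i\phi(xg_i)$.

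At every complex embedding, $V$ is a unitary representation of $G(\RR)$. Hence $T_g$ is normal, with norm at most the number of cosets $g_i$. A coset is determined by the lattice $g_i\widehat\ZZ^r$, which lies between $\|g\|\widehat\ZZ^r$ and $\|g\|^{-1}\widehat\ZZ^r$. So there are at most $\|g\|^{2r^2}$ cosets.

Finally, let $V^0$ be an adelic lattice in $V$ that is stable under $K^pJ$ and standard outside $\Sigma$. For suitable $C$, the operator $\|g\|^CT_g$ preserves the lattice of those $\phi$ with $\phi(x)\in xV^0$ for all $x$.
\end{proof}

\section{Functions on roots of unity}\label{S:roots}

\begin{notation}
Fix primitive $p^e$th roots of unity $\zeta_e$ with $\zeta_e^p=\zeta_{e-1}$. Let $P_e=\overline\QQ_p[Z]/(Z^{p^e}-1)$ be the space of functions on $\mu_{p^e}$. It has the Newton basis
\[
Q_{e,n}(Z)=\prod_{0\leq i<n}(Z-\zeta_e^i),\qquad0\leq n<p^e.
\]
For $s\in\RR$, define
\[
v_s\Big(\sum c_nQ_{e,n}\Big)=\min_n\big(v(c_n)+sn/p^e\big).
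\]
For $d$-tuples $\mathbf e$ and $\mathbf s$, let $P_{\mathbf e}=\bigotimes P_{e_i}$ be the space of functions on $\prod\mu_{p^{e_i}}$, with the tensor product valuation $v_{\mathbf s}$.
\end{notation}

\begin{lemma}\label{L:gauss}
Suppose that $0<s_i\leq p/(p-1)$ for all $i$. Then $v_{\mathbf s}$ is the quotient of the Gauss valuation of the polydisk $\{v(Z_i-1)\geq s_i/p^{e_i}\}$. It is invariant under
\begin{enumerate}
\item multiplication by monomials in the $Z_i$;
\item translation by elements of $\prod\mu_{p^{e_i}}$;
\item substitutions $Z_i\mapsto\prod_jZ_j^{g_{ij}}$, where $g\in\GL_d(\ZZ_p)$ and $g_{ij}=0$ unless $(e_i,s_i)=(e_j,s_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a disk $v(Z-1)\geq\sigma$, choose for each $n\geq0$ a monic polynomial of degree $n$ with all its roots in the disk. Any such family is an orthogonal basis of $\overline\QQ_p[Z]$ for the Gauss valuation, with values $n\sigma$. For $\sigma=s/p^e$ and $s\leq p/(p-1)$, the disk contains $\mu_{p^e}$. So we may use the family $Q_{e,n}\cdot(Z^{p^e}-1)^j$, whose members with $j>0$ span the kernel of the map to $P_e$. Taking tensor products proves the first claim.

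Each of the listed operations lifts to an operation on polynomials that does not decrease the Gauss valuation. For (3), replace the $g_{ij}$ by nearby non-negative integers, keeping the zeros. The inverse operations have the same form, so $v_{\mathbf s}$ is preserved.
\end{proof}

There are two natural ways to split $P_e$ into $p^a$ copies of $P_{e-a}$. The first nearly preserves the parameter $s$, and the second shifts it by $a$. In the next two lemmas $1\leq a<e$, and the implied constants depend only on $p$, $a$ and an upper bound for $s$.

\begin{lemma}\label{L:frob}
If $0<s\leq p/(p-1)$ and $h_y\in P_{e-a}$ for $0\leq y<p^a$, then
\[
v_s\Big(\sum_yZ^yh_y(Z^{p^a})\Big)=\min_yv_s(h_y)+O(p^{-e}).
\]
\end{lemma}

\begin{proof}
We may replace $Z^y$ by $(Z-1)^y$, because the change of basis lies in $\GL_{p^a}(\ZZ)$. By the previous proof, the $(Z-1)^n$ form an orthogonal basis of $P_{e-a}$, with values $sp^an/p^e$. Likewise the $(Z-1)^y(Z^{p^a}-1)^n$ form an orthogonal basis of $P_e$, with values $s(y+p^an)/p^e$.
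\end{proof}

\begin{lemma}\label{L:cosets}
Let $s\geq1/(p-1)$ and $h\in P_e$. Define $h_y\in P_{e-a}$ by $h_y(Z)=h(\zeta_e^yZ)$ for $0\leq y<p^a$. Then
\[
\min_yv_s(h_y)=v_{s+a}(h)+O(p^{-e}).
\]
\end{lemma}

\begin{proof}
By iteration we may assume that $a=1$. Write $\zeta=\zeta_e$, and put
\[
\rho=v(\zeta-1)=\frac1{p^{e-1}(p-1)},\qquad\sigma=\frac s{p^{e-1}}\geq\rho.
\]
For $k=pn+y$ with $0\leq y<p$, let $B_k$ be the function supported on $\zeta^y\mu_{p^{e-1}}$ with $B_k(\zeta^yZ)=Q_{e-1,n}(Z)$. The $B_k$ are orthogonal for the valuation $w(h)=\min_yv_s(h_y)$, and $w(B_k)=\lfloor k/p\rfloor\sigma$.

Write $Q_{e,k}=\sum_jb_{jk}B_j$. Both $Q_{e,k}$ and $B_k$ vanish at $1,\zeta,\dots,\zeta^{k-1}$ and not at $\zeta^k$. Hence $b_{jk}=0$ for $j<k$, and $b_{kk}=Q_{e,k}(\zeta^k)/B_k(\zeta^k)$. Up to a root of unity, $b_{kk}$ is the product of the $\zeta^k-\zeta^i$ over $i<k$ with $i\not\equiv k\bmod p$. Therefore
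\[
v(b_{kk})=(k-\lfloor k/p\rfloor)\rho.
\]
The polynomial $Q_{e,k}(\zeta^yZ)$ has Gauss valuation $k\rho$ on the disk $v(Z-1)\geq\rho$. Lemma~\ref{L:gauss}, applied to $P_{e-1}$ with parameter $1/(p-1)$, gives $v(b_{jk})+\lfloor j/p\rfloor\rho\geq k\rho$. Since $\sigma\geq\rho$, we obtain for $j\geq k$
\[
v(b_{jk})+w(B_j)\geq k\rho+\lfloor k/p\rfloor(\sigma-\rho),
\]
with equality when $j=k$. An integral triangular matrix with units on the diagonal has an integral inverse. So the $Q_{e,k}$ are orthogonal for $w$, with values
\[
k\rho+\lfloor k/p\rfloor(\sigma-\rho)=(s+1)k/p^e+O(p^{-e}).\qedhere
\]
\end{proof}

By taking tensor products, both lemmas extend to several variables and to functions with values in a valued vector space.

\section{Explicit computation of the $U_p$-operator}\label{S:Up}

In this section $G$ is arbitrary. We begin by choosing the level at $p$.

\begin{notation}
Put $e=\lfloor m_-/3\rfloor-C_0$, where $C_0$ is a large integer constant, and put $\varepsilon=p^{-e}$. We may assume that $e\geq2+\max a_\alpha$. Define
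\[
\bL=\bigoplus_{o\subset\Phi^+}p^{\lfloor(m_o-e)/2\rfloor}L_{-o},\qquad
\Lambda=\{X\in\fn:\xi([\bL,X])\subset p^{-e}\ZZ_p\}.
\]
The form $\xi([Y,X])$ on $\bar\fn\times\fn$ is $T$-invariant. In fixed bases of root vectors over $\overline\QQ_p$, it is diagonal with entries $\xi(H_\alpha)$. Hence $\Lambda$ is stable under $T_0$ and $\ft_0$, and $\bL\oplus\Lambda$ is a direct sum of lattices $\Lambda_o\subset\fg_o$ with
\begin{equation}\label{E:size}
p^{\lfloor(m_o-e)/2\rfloor+C}L_o\subset\Lambda_o\subset p^{\lfloor(m_o-e)/2\rfloor-C}L_o.
\end{equation}
Here $C$ does not depend on $C_0$. We have a perfect pairing
\[
\bL/p^e\times\Lambda/p^e\to\mu_{p^e},\qquad(Y,X)=\Psi(\xi([Y,X])).
\]
Finally, put $\ft_1=p^{e+2}\ft_0$ and
\begin{align*}
K&=\exp(\bL)\,T_0\exp(\Lambda),\\
J&=\exp(p^e\bL)\,T_0\exp(\Lambda),\\
H&=\exp(p^e\bL)\exp(\ft_1)\exp(p^e\Lambda).
\end{align*}
\end{notation}

\begin{proposition}\label{P:heis}
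\begin{enumerate}
\item $H\subset J\subset K$ are compact open subgroups, $H$ is normal in $K$, and $K=\exp(\Lambda)T_0\exp(\bL)$.
\item The exponential induces a group isomorphism $\Lambda/p^e\cong\exp(\Lambda)/\exp(p^e\Lambda)$, and likewise for $\bL$.
\item $\psi$ extends to a character $\psi_J$ of $J$ that is trivial on the two unipotent factors. Its restriction to $H$ is invariant under conjugation by $K$.
\item For $Y\in\bL$ and $X\in\Lambda$, we have $\exp Y\exp X=\exp X\exp Y\cdot h$ with $h\in H$ and $\psi_J(h)=(Y,X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\fk=\bL\oplus\ft_1\oplus\Lambda$ and $\fh=p^e\bL\oplus\ft_1\oplus p^e\Lambda$. We claim that
\begin{equation}\label{E:brackets}
[\fk,\fk]\subset p^2\fh,\qquad\xi([\fk,\fh])\subset\ZZ_p.
\end{equation}
The second inclusion follows from the definition of $\Lambda$. The first is clear for brackets with $\ft_1$.

Suppose that $\gamma=\alpha+\beta$ is a relation among roots. Then $H_\gamma$ is a rational combination of $H_\alpha$ and $H_\beta$, so $m_\gamma\leq\max(m_\alpha,m_\beta)+C$. Thus $m_\alpha+m_\beta\geq m_\gamma+m_--C$. By \eqref{E:size}, the component of $[\Lambda_o,\Lambda_{o'}]$ in any $\fg_{o''}$ lies in $p^jL_{o''}$ with $j\geq(m_{o''}+m_-)/2-e-C$. It therefore lies in $p^{e+2}\Lambda_{o''}$ as soon as $m_-\geq3e+C$, which holds if $C_0$ is large. The component in $\ft$ lies in $p^j\ft_0$ with $j\geq m_--e-C\geq e+4$. This proves \eqref{E:brackets}.

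It follows that $\exp\fk$ is a uniform pro-$p$ group, that $\exp\fh$ is a normal subgroup, and that the quotient is $\fk/\fh$. A uniform group whose Lie algebra is a direct sum of subalgebras is the product of their exponentials, in any order. As $T_0$ normalizes all the factors, we get $H=\exp\fh$, $K=T_0\exp\fk$ and $J=T_0H\exp\Lambda$. This proves (1) and (2).

The terms of degree $k$ in the Campbell--Hausdorff series have denominators dividing $p^{k-1}$ \cite{La}. The same holds for the series that express conjugation and commutators. By \eqref{E:brackets}, a bracket of $k\geq3$ elements of $\fk$ lies in $p^{2(k-2)}[\fk,\fh]$. Since $2(k-2)\geq k-1$, all terms of degree at least $3$ are killed by $\Psi\circ\xi$. So are $[\fk,\fh]$ and $\frac12[\fh,\fh]$, because $[\fh,\fh]\subset p^e[\fk,\fh]$. Hence $\psi_H=\Psi\circ\xi\circ\log$ is a $K$-invariant character of $H$, and it satisfies (4).

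Modulo $\ker\psi_H$, the group $H\exp\Lambda$ is the direct product of $H/\ker\psi_H$ and $\Lambda/p^e$. So $\psi_H$ has a unique extension to $H\exp\Lambda$ that is trivial on $\exp\Lambda$. This extension is $T_0$-invariant, and it agrees with $\psi$ on $T_0\cap H\exp\Lambda=\exp\ft_1$. This proves (3).
\end{proof}

\subsection{Coordinates}
Put $S=\cA^{J,\psi_J}$. Choose a basis $X_1,\dots,X_d$ of $\Lambda$ that is a union of bases of the $\Lambda_o$. Then $\Ad(t)X_i=p^{a_i}X_i$, where $\mathbf a=(a_i)$ lists the $a_\alpha$. The coordinates $Z_i=(Y,X_i)$ identify $\bL/p^e$ with $\mu_{p^e}^d$. In these coordinates $\Ad(t)^{-1}$ is the map $Z\mapsto Z^{p^{\mathbf a}}=(Z_i^{p^{a_i}})_i$. Write $\mathbf e=(e,\dots,e)$.

For $f\in S$ and $x\in\cX$, define $f_x\in P_{\mathbf e}\otimes V$ by
\[
f_x(Y)=(\exp(Y)f)(x).
\]
Fix a set $\Omega$ of representatives for $\cX/K$. The group $K$ acts freely, and the elements $\exp Y$ represent $K/J$. So $f\mapsto(f_x)_{x\in\Omega}$ is an isomorphism
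\begin{equation}\label{E:coords}
S\cong\bigoplus_{x\in\Omega}P_{\mathbf e}\otimes V.
\end{equation}
For $k\in K$ we have $k\cdot f_{xk}(Y)=(k\exp(Y)f)(x)$. Proposition~\ref{P:heis} therefore gives
\begin{equation}\label{E:transform}
k\cdot f_{xk}(Y)=
\begin{cases}
f_x(Y+Y')&\text{if }k=\exp Y',\ Y'\in\bL,\\
(Y,X)^{-1}f_x(Y)&\text{if }k=\exp X,\ X\in\Lambda,\\
\psi(k)f_x(\Ad(k)Y)&\text{if }k\in T_0.
\end{cases}
\end{equation}

Let $y$ run over the $d$-tuples of integers with $0\leq y_i<p^{a_i}$. The elements $n_y=\exp(\sum y_iX_i)$ represent $\exp(\Lambda)/t\exp(\Lambda)t^{-1}$. The Hecke operator of $JtJ$ on $S$ is $U_pf=\sum_yn_ytf$.

\begin{proposition}\label{P:formula}
For $f\in S$ and $x\in\cX$,
\[
(U_pf)_x(Z)=\sum_yZ^y\;n_yt\cdot f_{xn_yt}(Z^{p^{\mathbf a}}).
\]
\end{proposition}

\begin{proof}
The three factors of $H$ are contained in those of $tJt^{-1}$, so $H$ acts on $tf$ by $\psi_J$. By Proposition~\ref{P:heis}(4),
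\[
\exp(Y)n_ytf=Z^y\,n_y\exp(Y)tf=Z^y\,n_yt\exp(\Ad(t)^{-1}Y)f.
\]
Evaluate at $x$ and sum over $y$.
\end{proof}

\subsection{A family of valuations}\label{SS:family}
Fix a basis of $V$ consisting of weight vectors. For $u\in\RR$, let $v^V_u$ be the valuation for which this basis is orthogonal and a basis vector of weight $\nu$ has value $u\langle\nu,\omega\rangle$. Then $v_u^V(tz)=v^V_{u+1}(z)$. The group $K$ preserves $v_u^V$ for $0\leq u\leq2$. Indeed, $T_0$ scales the weight vectors by units, and $\exp\Lambda$ and $\exp\bL$ are close to the identity because $m_-$ is large.

Put $\mathbf s(u)=\big(\frac1{p-1}+ua_i\big)_i$ and $u_0=1/\max a_i$. For $f\in S$, define
\[
\varphi_f(u)=\min_{x\in\Omega}\,(v_{\mathbf s(u)}\otimes v_u^V)(f_x).
\]
After rescaling, the Newton bases and weight vectors give a basis $f_1,\dots,f_R$ of $S$, where for now $R=\dim S$, such that
\begin{equation}\label{E:profile}
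\varphi_{\sum c_jf_j}(u)=\min_j\big(v(c_j)+u\ell_j\big).
\end{equation}
Here $\ell_1\leq\dots\leq\ell_R$ are the numbers
\[
\langle\nu,\omega\rangle+\sum_ia_in_i/p^e\qquad(\nu\text{ a weight of }V,\ 0\leq n_i<p^e),
\]
each repeated $\#\Omega$ times. Their distribution is obtained from that of $\langle\Xi,\omega\rangle$ by rounding each $x_\alpha$ in \eqref{E:model} down to a multiple of $\varepsilon$. Since $\sF$ is Lipschitz, it follows that
\begin{equation}\label{E:ell}
\sum_{j\leq n}\ell_j=R\int_0^{n/R}\sF^{-1}(y)\,dy+O(n\varepsilon),\qquad
\#\{j:\ell_j\leq\tau\}=R\big(\sF(\tau)+O(\varepsilon)\big).
\end{equation}

\begin{theorem}\label{T:shift}
Let $0\leq u\leq u_0$ and $0\neq f\in S$.
\begin{enumerate}
\item The number $(v_{\mathbf s(u)}\otimes v_u^V)(f_x)$ depends only on the coset $xK$. In particular, $\varphi_{Tf}(u)\geq\varphi_f(u)$ for all $T\in\cH$.
\item $\varphi_{U_pf}(u)=\varphi_f(u+1)+O(\varepsilon)$.
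\end{enumerate}
\end{theorem}

\begin{proof}
The entries of $\mathbf s(u)$ lie in $[\frac1{p-1},\frac p{p-1}]$, so all three lemmas of Section~\ref{S:roots} apply. The group $T_0$ preserves each $\Lambda_o$, and $a_i$ is constant on the basis of $\Lambda_o$. So the first claim of (1) follows from \eqref{E:transform} and Lemma~\ref{L:gauss}. The minimum defining $\varphi_f(u)$ may therefore be taken over all $x\in\cX$. The second claim follows, since $(T_gf)_x=\sum_if_{xg_i}$.

For (2), restrict $f_x$ to the subgroup $\prod\mu_{p^{e-a_i}}$. This gives $f_x'\in P_{\mathbf e-\mathbf a}\otimes V$. Put
\[
w(x)=(v_{\mathbf s(u)}\otimes v^V_{u+1})(f'_x).
\]
Let $K'$ be the group generated by $\exp(\Ad(t)^{-1}\bL)$, $T_0$ and $\exp\Lambda$. By \eqref{E:transform} and Lemma~\ref{L:gauss}, the function $w$ is right $K'$-invariant. We compute $\min_{\cX}w$ in two ways.

First, $K=\exp(\Lambda)T_0\exp(\bL)$ is the union of the cosets $n_ytK't^{-1}$. Since $\cX=\cX t$, the sets $xn_ytK'$ with $x\in\Omega$ cover $\cX$. By Proposition~\ref{P:formula} and Lemma~\ref{L:frob},
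\[
\varphi_{U_pf}(u)=\min_{x\in\Omega}\min_yw(xn_yt)+O(\varepsilon)=\min_{\cX}w+O(\varepsilon).
\]

Second, let $Y_y\in\bL$ have coordinates $(\zeta_e^{y_i})_i$. Then $K=\exp(\bL)T_0\exp(\Lambda)$ is the union of the cosets $\exp(Y_y)K'$. By \eqref{E:transform}, the function $f'_{x\exp Y_y}$ is $Z\mapsto f_x(\zeta_e^yZ)$, up to an isometry of $V$. As $\mathbf s(u)+\mathbf a=\mathbf s(u+1)$, Lemma~\ref{L:cosets} gives
\[
\min_{\cX}w=\min_{x\in\Omega}\min_yw(x\exp Y_y)=\varphi_f(u+1)+O(\varepsilon).\qedhere
\]
\end{proof}

\begin{corollary}\label{C:jacquet}
The natural map $S\to S(\psi)$ is a Hecke-equivariant isomorphism. We have $R=c_0\dim V\prod_\alpha p^{m_\alpha}$, with $c_0>0$ independent of $\psi$.
\end{corollary}

\begin{proof}
The map intertwines $\sum_yn_yt$ with $p^{\sum a_\alpha}t$. Since $J$ has an Iwahori decomposition, Jacquet's lemma \cite[\S\S3.3, 4.1]{Ca} shows that the map is surjective and that its kernel is killed by a power of $U_p$. By Theorem~\ref{T:shift}(2), $U_p$ is injective on $S$.

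We have $R=\#(\cX/J)\dim V$, and $\#(\cX/J)$ is inversely proportional to $\mathrm{vol}(p^e\bL)\,\mathrm{vol}(\Lambda)$. These two lattices are dual under $\xi([\cdot,\cdot])$. The determinant of this form has absolute value a constant times $\prod p^{m_\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}]
Let $\Delta$ be the diagonal matrix with entries $p^{\ell_j}$, and write the matrix of $U_p$ in the basis $(f_j)$ as $M\Delta$. Theorem~\ref{T:shift}(2) at $u=0$ shows that all entries of $M$ and $M^{-1}$ have valuation at least $-C\varepsilon$. So every $n\times n$ minor of $U_p$ has valuation at least $\ell_1+\dots+\ell_n-Cn\varepsilon$, and $v(\det U_p)=\sum\ell_j+O(R\varepsilon)$. Now apply \eqref{E:ell}.
\end{proof}

\section{Examples}\label{S:examples}

\begin{example}
Let $G$ be of type (Q), let $t=\mathrm{diag}(p,1)$, and let $V$ be trivial. The forms correspond to Hilbert modular forms of parallel weight two, and $d=[F:\QQ]$. The limit law is that of a sum of $d$ independent uniform variables:
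\[
\sF(\tau)=\frac1{d!}\sum_{j=0}^d(-1)^j\binom dj\max(\tau-j,0)^d.
\]
For $F=\QQ$ this is the uniform law that follows from \cite{LWX}. For a real quadratic field the density is $1-|\tau-1|$ on $[0,2]$, whether $p$ is split, inert or ramified.
\end{example}

\begin{example}
Let $G$ be of type (U) in $n$ variables, let $V$ be trivial, and consider a place with $F_v=\QQ_p$. Add $(0,1,\dots,n-1)$ to the corresponding component of $\Xi$. Its $i$th coordinate becomes $\sum_{j\neq i}x_{ij}$, where the $x_{ij}$ with $i<j$ are independent and uniform, and $x_{ji}=1-x_{ij}$. The support is the convex hull of the permutations of $(0,1,\dots,n-1)$.
\end{example}

\begin{example}\label{Ex:cycle}
Theorem~\ref{T:shift}(2) alone does not determine the slopes. Take $\ell_j=j/R$ in \eqref{E:profile}, let $\pi$ be the $R$-cycle $(1\,3\,5\cdots6\,4\,2)$, and put $Uf_j=p^{\ell_j}f_{\pi(j)}$. Then $\varphi_{Uf}(u)=\varphi_f(u+1)+O(1/R)$ for $0\leq u\leq1$. Yet $U^R$ is a scalar, so all slopes are equal. The eigenvectors of $U$ are very far from orthogonal, and this is what we rule out next.
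\end{example}

\section{Attaining the lower bound}\label{S:upper}

Write $S=\bigoplus_\theta S_\theta$ for the decomposition into $\cH$-eigenspaces. The global input is the following.

\begin{hypothesis}\label{H:hecke}
For all $\psi$ with $m_-$ sufficiently large:
\begin{enumerate}
\item $U_p$ acts by a scalar on each $S_\theta$;
\item the eigensystems $\theta$ occurring in $S$ are linearly independent as functions on the set of $T_g$ with $\|g\|\leq p^{Cm}$.
\end{enumerate}
\end{hypothesis}

\subsection{Facts about automorphic representations}\label{SS:facts}
We use the following known results.

(a) Let $G$ be of type (U) in $n$ variables, and let $\pi$ be an automorphic representation of $G$. By \cite[Corollaire~5.3]{Lab}, there is an isobaric sum $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_l$ on $\GL_n$ over $E$, with each $\Pi_i$ discrete and conjugate self-dual, such that the following holds. The representation $\Pi$ is the local base change of $\pi$ at split places and at places where $\pi$ is unramified, and its infinitesimal character is determined by that of $\pi$.

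For type (Q) and $\pi$ of infinite dimension, let $\Pi$ be the Jacquet--Langlands transfer of $\pi$. It is cuspidal with trivial central character. In this case we put $E=F$, $n=2$ and $l=1$.

(b) Let $\sigma,\sigma'$ be unitary cuspidal representations of general linear groups of rank at most $n$ over $E$. Suppose that their central characters are trivial on $\RR_{>0}$ and their analytic conductors are at most $Q$, where $Q\geq2$. In $\mathrm{Re}(s)\geq\frac12$, the function $L(s,\sigma'\times\tilde\sigma)$ is holomorphic, except for a simple pole at $s=1$ when $\sigma\cong\sigma'$. Away from $s=1$ it is bounded by a power of $Q(2+|s|)$. Its local parameters at a finite place $w$ are at most $(\mathrm Nw)^{1-2/(n^2+1)}$ in absolute value. For these facts see \cite[\S1]{Br}. Finally, its leading Laurent coefficient at $s=1$ has absolute value at least $Q^{-C}$ \cite[Theorems~3 and~5]{Br}.

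\begin{proposition}\label{P:hyp}
Hypothesis~\ref{H:hecke} holds for groups of type \textup{(Q)} and \textup{(U)}.
\end{proposition}

\begin{proof}
Let $\pi$ contribute to $S_\theta$. Then $\pi_p$ embeds in a principal series whose inducing character extends $\psi$. Since all $m_\alpha$ are large, the $n$ characters at each place above $p$ have pairwise distinct restrictions to the units. This has three consequences.
\begin{itemize}
\item The $\psi$-part of the Jacquet module of $\pi_p$ is one-dimensional.
\item $\pi$ has infinite dimension, and each $\Pi_i$ is cuspidal. Indeed, by M{\oe}glin--Waldspurger \cite{MW}, a residual $\Pi_i$ would produce two characters with unramified ratio.
\item The $\Pi_i$ are pairwise non-isomorphic.
\end{itemize}
Unramified base change is injective. So $\theta$ and $\Pi$ determine each other, by strong multiplicity one. Also $\Pi$ determines $\pi_p$. This proves (1).

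At a tame place, a representation with a vector fixed by a given open subgroup has bounded conductor. Above $p$ the conductor exponents are $O(m)$. So the $\Pi_i$ have analytic conductor at most $p^{Cm}$. Their central characters are trivial on $\RR_{>0}$; in type (U) this follows from conjugate self-duality.

Let $\Pi,\Pi'$ correspond to $\theta,\theta'$. Cauchy's identity gives
\[
L^\Sigma(s,\Pi'\times\tilde\Pi)=\sum_\kappa\mathsf s_\kappa(\Pi')\,\mathsf s_\kappa(\tilde\Pi)\,\mathrm N(\kappa)^{-s}.
\]
Here $\kappa=(\kappa_w)$ runs over finitely supported families of partitions with at most $n$ parts, indexed by the finite places of $E$ outside $\Sigma$. We write $\mathrm N(\kappa)=\prod(\mathrm Nw)^{|\kappa_w|}$, and $\mathsf s_\kappa$ for the product of the Schur polynomials of the Satake parameters.

By the Satake isomorphism, each elementary symmetric function of the parameters at $w$ is the eigenvalue of an element of $\cH\otimes\CC$ supported in height at most $(\mathrm Nw)^C$. The Schur polynomial of $\kappa_w$ has degree at most $|\kappa_w|$ in these functions. Hence $\mathsf s_\kappa(\Pi')=\theta'(T_\kappa)$, where $T_\kappa$ is independent of $\theta'$ and supported in height at most $\mathrm N(\kappa)^C$.

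The order of the pole of $L^\Sigma(s,\Pi'\times\tilde\Pi)$ at $s=1$ is the number of constituents common to $\Pi$ and $\Pi'$. If $\Pi$ has $l$ constituents, this order is $l$ when $\theta'=\theta$, and is less than $l$ otherwise. Let $b_\theta$ be the leading coefficient when $\theta'=\theta$. By \ref{SS:facts}(b), we have $|b_\theta|\geq p^{-Cm}$. Here removing the Euler factors above $\Sigma$ costs only a constant, by the bound on the local parameters.

Fix a smooth function $h_1$ with compact support in $(1,2)$ whose Mellin transform satisfies $\hat h_1(1)=1$. Put $h_l=(-x\frac d{dx}-1)^{l-1}h_1$, so that $\hat h_l(s)=(s-1)^{l-1}\hat h_1(s)$. For $M\geq1$, define
\[
T_\theta=\frac1{b_\theta M}\sum_\kappa h_l\big(\mathrm N(\kappa)/M\big)\,\mathsf s_\kappa(\tilde\Pi)\,T_\kappa.
\]
Apply Mellin inversion and move the contour to $\mathrm{Re}(s)=\frac12$. The integrand has a pole only if $\theta'=\theta$, and we obtain
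\[
\theta'(T_\theta)=\delta_{\theta\theta'}+O\big(p^{Cm}M^{-1/2}\big).
\]
There are at most $R\leq p^{Cm}$ eigensystems. If $M$ is a large fixed power of $p^m$, the matrix $(\theta'(T_\theta))$ is diagonally dominant, and so invertible. This proves (2).
\end{proof}

\begin{notation}
From now on $G$ is any group satisfying Hypothesis~\ref{H:hecke}. We work over a finite extension of $\QQ_p$ over which the basis $(f_j)$ and all eigenvalues are defined. Let $\cO$ be its ring of integers and $\varpi$ a uniformizer. We normalize lengths so that $\cO/(c)$ has length $v(c)$. Put
\[
\cL=\{f\in S:\varphi_f(0)\geq0\},\qquad\cL_0=\bigoplus_\theta(\cL\cap S_\theta).
\]
By Theorem~\ref{T:shift}(1), the lattice $\cL$ is stable under $\cH$.
\end{notation}

\begin{proposition}\label{P:index}
The length of $\cL/\cL_0$ is $O(mR)$.
\end{proposition}

\begin{proof}
List the eigensystems as $\theta_1,\dots,\theta_q$, so that the dimensions $R_i=\dim S_{\theta_i}$ are non-increasing. Put $R_{q+1}=0$. Let $c_i$ be the least valuation of $\theta_i(T)$, for $T\in\cH\otimes\cO$ killed by $\theta_1,\dots,\theta_{i-1}$.

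Put $\cL_{\leq i}=\cL\cap(S_{\theta_1}\oplus\dots\oplus S_{\theta_i})$. An operator $T$ attaining $c_i$ acts on $\cL_{\leq i}$ as $\theta_i(T)$ times the projection to $S_{\theta_i}$. So the quotient of $\cL_{\leq i}$ by $\cL_{\leq i-1}\oplus(\cL\cap S_{\theta_i})$ is killed by $\theta_i(T)$. This quotient has at most $R_i$ generators. Hence
\begin{equation}\label{E:abel}
\mathrm{length}(\cL/\cL_0)\leq\sum_iR_ic_i=\sum_i(R_i-R_{i+1})(c_1+\dots+c_i).
\end{equation}
Since $\sum_i(R_i-R_{i+1})\,i=R$, it suffices to show that $c_1+\dots+c_i=O(mi)$ whenever $R_i>R_{i+1}$.

The sum $c_1+\dots+c_i$ is the colength of the image of $\cH\otimes\cO$ in $\cO^i$ under $(\theta_1,\dots,\theta_i)$. By Hypothesis~\ref{H:hecke}(2), there are $g_1,\dots,g_i$ of height at most $p^{Cm}$ such that
\[
\mathsf D=\det\big(\|g_k\|^C\theta_j(T_{g_k})\big)_{j,k\leq i}\neq0.
\]
The colength is at most $v(\mathsf D)$. By Lemma~\ref{L:algebraic}, $\mathsf D$ is an algebraic integer whose conjugates are at most $i!\,p^{Cmi}$ in absolute value. As $i\leq R\leq p^{Cm}$, they are at most $p^{C'mi}$.

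The prime-to-$p$ part of the order of $\psi$ is bounded. So $k_0(\psi)$ lies in a field $k_2=k_1(\mu_{p^b})$, where $k_1$ is a fixed Galois number field. Since $R_i>R_{i+1}$, the group $\mathrm{Gal}(\overline\QQ/k_2)$ permutes $\theta_1,\dots,\theta_i$. Hence $\mathsf D^2\in k_2$. The field $k_2$ is Galois over $\QQ$ and has at most $[k_1:\QQ]$ primes above $p$. Therefore
\[
\frac{[k_2:\QQ]}{[k_1:\QQ]}\,v(\mathsf D^2)\leq v\big(\mathrm N_{k_2/\QQ}\mathsf D^2\big)\leq\log_p\big|\mathrm N_{k_2/\QQ}\mathsf D^2\big|\leq2C'mi\,[k_2:\QQ].
\]
This gives $v(\mathsf D)=O(mi)$.
\end{proof}

We next control the powers of $U_p$. For $0\neq f\in S$, put
\[
\lambda(f)=\frac{\varphi_f(u_0)-\varphi_f(0)}{u_0}.
\]

\begin{lemma}\label{L:powers}
For every $k\in\ZZ$ we have $\varphi_{U_p^kf}(0)\leq\varphi_f(0)+k\lambda(f)+Ck^2\varepsilon$.
\end{lemma}

\begin{proof}
By \eqref{E:profile}, the function $\varphi_f$ is concave. So its mean slopes on the intervals $[1,1+u_0]$, $[0,1]$ and $[0,u_0]$ are in non-decreasing order. By Theorem~\ref{T:shift}(2), this gives
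\[
\lambda(U_pf)-C\varepsilon\ \leq\ \varphi_{U_pf}(0)-\varphi_f(0)\ \leq\ \lambda(f)+C\varepsilon.
\]
For $j\geq0$ we deduce that $\lambda(U_p^jf)\leq\lambda(f)+2Cj\varepsilon$ and $\lambda(U_p^{-j}f)\geq\lambda(f)-2Cj\varepsilon$. If $k>0$, sum the right-hand inequality over the vectors $f,\dots,U_p^{k-1}f$. If $k<0$, sum the left-hand inequality over $U_p^{-1}f,\dots,U_p^kf$.
\end{proof}

\begin{proposition}\label{P:count}
Let $W\subset S$ be a sum of eigenspaces $S_\theta$, and let $W'\subset W$ be a subspace such that $\lambda(f)\leq\tau$ for all non-zero $f\in W'$. Then $U_p$ has at least $\dim W'-C\eta R$ slopes on $W$ that are $\leq\tau+C\eta$.

If instead $\lambda(f)\geq\tau$ on $W'$, the same bound holds for the number of slopes that are $\geq\tau-C\eta$.
\end{proposition}

\begin{proof}
We may assume that $\eta\leq1$. Note that $m\varepsilon=O(\eta^3)$.

Choose a basis of $\cL$ adapted to the elementary divisors of $\cL_0$. Let $S'$ be spanned by the basis vectors whose elementary divisor has valuation at most $m/\eta$. By Proposition~\ref{P:index}, $S'$ has codimension $O(\eta R)$ in $S$. If $f\in S'$ has components $f_\theta\in S_\theta$, then
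\[
\min_\theta\varphi_{f_\theta}(0)\geq\varphi_f(0)-m/\eta.
\]

Suppose that a non-zero $f\in W'\cap S'$ has components only in eigenspaces of slope at least $\tau+\eta'$. Take $k=\lceil m/\eta^2\rceil$. By Hypothesis~\ref{H:hecke}(1) and Lemma~\ref{L:powers},
\[
\varphi_f(0)-m/\eta+k(\tau+\eta')\ \leq\ \varphi_{U_p^kf}(0)\ \leq\ \varphi_f(0)+k\tau+Ck^2\varepsilon.
\]
Hence $\eta'\leq m/(k\eta)+Ck\varepsilon=O(\eta)$. So for large $C$, the space $W'\cap S'$ meets the part of $W$ of slope $>\tau+C\eta$ trivially. Comparing dimensions proves the first claim. The second is proved in the same way, using $U_p^{-k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
By \eqref{E:profile}, we have $\lambda\leq\tau$ on the span of the $f_j$ with $\ell_j\leq\tau$. We have $\lambda\geq\tau$ on the span of the other $f_j$. Apply Proposition~\ref{P:count} to both spaces, with $W=S$, and use \eqref{E:ell}. This gives
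\[
\#\{n:s_n\leq\tau+C\eta\}\geq R(\sF(\tau)-C\eta),\qquad
\#\{n:s_n\geq\tau-C\eta\}\geq R(1-\sF(\tau)-C\eta).
\]
The theorem follows because $\sF$ is Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:C}]
Put $\tau_0=\min_\nu\langle\nu,\omega\rangle$ and $a_-=\min a_\alpha$. The lowest weight of $V$ has multiplicity one, and every other weight satisfies $\langle\nu,\omega\rangle\geq\tau_0+a_-$. Computing the volume of a simplex, we find
\[
\sF(\tau_0+h)=\frac{h^d}{d!\,\dim V\prod a_\alpha}\qquad(0\leq h\leq a_-).
\]
Take $c=\frac12\sF(\tau_0+a_-)$. Theorem~\ref{T:B} gives $\sF(s_n)=n/R+O(\eta)\sim n/R$. Solve for $s_n$ and substitute the value of $R$.
\end{proof}

Let $\chi$ be an eigencharacter of $T(\QQ_p)$ on $S(\psi)$. Its \emph{Newton point} is the element of $X^*(A)\otimes\RR$ whose pairing with any cocharacter $\omega$ is $v(\chi(\omega(p)))+\sum_{\alpha\in\Phi^+}\langle\alpha,\omega\rangle$.

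\begin{corollary}\label{C:vector}
Along any sequence of characters $\psi$ with $\eta\to0$, the Newton points, counted with multiplicity, equidistribute for the law of $\Xi$.
\end{corollary}

\begin{proof}
By Theorem~\ref{T:B}, the pairings with each strictly dominant $\omega$ converge in law. These $\omega$ span, so the sequence of measures is tight and every limit has compact support. The Fourier transform of a limit is then entire. It agrees with that of $\Xi$ on the lines $\RR\omega$, which are dense in an open cone. So the two transforms are equal.
\end{proof}

\section{Separation by residual eigensystems}\label{S:residual}

Assume that $T_0$ is a pro-$p$ group. Fix a pro-$p$ compact open subgroup $K_*\supset T_0$ of $G(\QQ_p)$. It contains $K$ when $m_-$ is large. For $\bar\theta:\cH\to\overline{\mathbb F}_p$, consider the space of $\overline{\mathbb F}_p$-valued functions on $\cX/K_*$. Let $\delta(\bar\theta)$ be the dimension of its generalized $\bar\theta$-eigenspace, divided by $\#(\cX/K_*)$. Only finitely many $\delta(\bar\theta)$ are non-zero, and their sum is $1$. We enlarge $\cO$ so that $\mathbb F=\cO/\varpi$ contains the values of these $\bar\theta$.

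For a finite-dimensional smooth $\mathbb F$-representation $M$ of $K$, let $S(M)$ be the $\cH$-module of $K$-equivariant functions $\cX\to M$.

\begin{lemma}\label{L:proportion}
We have $\dim S(M)_{\bar\theta}=\delta(\bar\theta)\dim S(M)$.
\end{lemma}

\begin{proof}
After inducing $M$ to $K_*$, we may replace $K$ by $K_*$. The functor $S(-)$ is exact, since $K_*$ acts freely on $\cX$. Every composition factor of $M$ is trivial, since $K_*$ is pro-$p$. For trivial $M$ the claim is the definition of $\delta(\bar\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:D}]
We may view $P_{\mathbf e}\otimes V$ as the space of $J$-equivariant $V$-valued functions on $K$. Then $K$ acts on it by left translation, and $S$ is the space of $K$-equivariant maps $\cX\to P_{\mathbf e}\otimes V$. By Theorem~\ref{T:shift}(1), this action preserves the valuations $w_u=v_{\mathbf s(u)}\otimes v^V_u$ for $u=0$ and $u=u_0$.

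Let $M$ be the reduction modulo $\varpi$ of the lattice $\{w_0\geq0\}$, so that $\cL/\varpi=S(M)$. Let $M_{>\tau}\subset M$ be the image of
\[
\{z:w_0(z)\geq0,\ w_{u_0}(z)>u_0\tau\}.
\]
This is a $K$-submodule. By \eqref{E:profile}, $S(M_{>\tau})$ is spanned by the reductions of the $f_j$ with $\ell_j>\tau$.

Choose a complement to $S(M_{>\tau})_{\bar\theta}$ in $S(M)_{\bar\theta}=\cL_{\bar\theta}/\varpi$. Lift it to a direct summand of the $\cO$-module $\cL_{\bar\theta}$, and let $W'\subset S_{\bar\theta}$ be the span of the lift. By Lemma~\ref{L:proportion},
\[
\dim W'=\delta(\bar\theta)\,\#\{j:\ell_j\leq\tau\}.
\]
Let $f\in W'$ satisfy $\varphi_f(0)=0$. Its reduction does not lie in $S(M_{>\tau})$, so $f$ has a unit coefficient on some $f_j$ with $\ell_j\leq\tau$. Hence $\varphi_f(u_0)\leq u_0\tau$, that is, $\lambda(f)\leq\tau$.

Apply Proposition~\ref{P:count} with $W=S_{\bar\theta}$, and use \eqref{E:ell} and the Lipschitz property of $\sF$. The number of slopes $\leq\tau$ on $S_{\bar\theta}$ is then at least $R(\delta(\bar\theta)\sF(\tau)-C\eta)$. This holds for each of the finitely many $\bar\theta$ with $\delta(\bar\theta)>0$. By Theorem~\ref{T:B}, the sum of these counts over all $\bar\theta$ is $R(\sF(\tau)+O(\eta))$. The matching upper bounds follow.
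\end{proof}

\begin{thebibliography}{LTXZ}
\bibitem[B1]{B1} C. Birkbeck, \emph{Slopes of overconvergent Hilbert modular forms}, arXiv:1710.09769.
\bibitem[B2]{B2} C. Birkbeck, \emph{$2$-adic slopes of Hilbert modular forms over $\QQ(\sqrt5)$}, arXiv:1811.04799.
\bibitem[Br]{Br} F. Brumley, \emph{Effective multiplicity one on $\GL_n$ and narrow zero-free regions for Rankin--Selberg $L$-functions}, Amer. J. Math. 128 (2006); arXiv:math/0306052.
\bibitem[BK]{BK} K. Buzzard and L. Kilford, \emph{The $2$-adic eigencurve at the boundary of weight space}, Compos. Math. 141 (2005).
\bibitem[Ca]{Ca} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.
\bibitem[CM]{CM} R. Coleman and B. Mazur, \emph{The eigencurve}, in Galois representations in arithmetic algebraic geometry, Cambridge, 1998.
\bibitem[DY]{DY} H. Diao and Z. Yao, \emph{The halo conjecture for $\GL_2$}, preprint, 2023.
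\bibitem[DK]{DK} W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).
\bibitem[FT]{FT} F. Faure and M. Tsujii, \emph{Prequantum transfer operator for symplectic Anosov diffeomorphism}, Ast\'erisque 375 (2015).
\bibitem[JN]{JN} C. Johansson and J. Newton, \emph{Parallel weight $2$ points on Hilbert modular eigenvarieties and the parity conjecture}, Forum Math. Sigma 7 (2019).
\bibitem[Lab]{Lab} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press, 2011.
\bibitem[La]{La} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).
\bibitem[LTXZ]{LTXZ} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.
\bibitem[LWX]{LWX} R. Liu, D. Wan and L. Xiao, \emph{The eigencurve over the boundary of weight space}, Duke Math. J. 166 (2017).
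\bibitem[Loe]{Loe} D. Loeffler, \emph{Overconvergent algebraic automorphic forms}, Proc. London Math. Soc. 102 (2011).
\bibitem[MW]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'ENS 22 (1989).
\bibitem[Mu]{Mu} M. R. Murty, \emph{Bounds for congruence primes}, Proc. Sympos. Pure Math. 66, Part 1, 1999.
\bibitem[NT]{NT} J. Newton and J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms}, Publ. Math. IH\'ES 134 (2021).
\bibitem[Op]{Op} A. Ophir, \emph{On the rigidity of invariant norms on the $p$-adic Schr\"odinger representation}, arXiv:2101.00342.
\bibitem[OdS]{OdS} A. Ophir and E. de Shalit, \emph{$q$-binomials and non-continuity of the $p$-adic Fourier transform}, arXiv:1607.03670.
\bibitem[RZ]{RZ} R. Ren and B. Zhao, \emph{Spectral halo for Hilbert modular forms}, Math. Ann. 382 (2022).
\bibitem[Ro]{Ro} A. Roche, \emph{Types and Hecke algebras for principal series representations of split reductive $p$-adic groups}, Ann. Sci. \'ENS 31 (1998).
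\bibitem[WXZ]{WXZ} D. Wan, L. Xiao and J. Zhang, \emph{Slopes of eigencurves over boundary disks}, Math. Ann. 369 (2017).
\bibitem[Ye]{Ye} L. Ye, \emph{Slopes in eigenvarieties for definite unitary groups}, arXiv:2004.12490.
\end{thebibliography}

\end{document}
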